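\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\fm}{\mathfrak m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\U}{\mathrm U}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Eisenstein cohomology and Bloch--Kato for $\GL_n$]{Eisenstein cohomology for CM fields and the Bloch--Kato conjecture for $\GL_n$ in analytic rank zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

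\begin{abstract}
Let $\pi$ be a regular algebraic cuspidal representation of $\GL_n$ over a CM field containing an imaginary quadratic field. Suppose that $\pi$ is an ordinary principal series at a totally split odd prime $p$, that its $p$-adic Galois representation has large image and is independent of its complex conjugate, and that its $L$-function has at least two critical points. We prove that the Bloch--Kato Selmer group vanishes at every critical point where the $L$-function does not. This gives the analogue of Kato's theorem for Bianchi newforms of weight at least $3$ that are neither CM nor twists of their conjugates. No Euler system is used. We show that the Selmer group controls whether the Eisenstein cohomology of $\GL_{n+1}$ restricts isomorphically to one face of the Borel--Serre boundary.
\end{abstract}

\maketitle

\section*{Introduction}

In this paper Eisenstein cohomology is used to bound Selmer groups from above. Ribet \cite{Ri} produced Selmer classes from congruences between Eisenstein series and cusp forms. Berger \cite{Be}, following ideas of Harder, ran this argument in the Betti cohomology of $\GL_2$ over an imaginary quadratic field. He obtained the lower bound predicted by Bloch and Kato for certain Hecke characters, and proposed extending the method to groups of higher rank. For Hecke characters of an imaginary quadratic field one also has elliptic units. For a representation of $\GL_n$ over a CM field that is not conjugate self-dual, neither a motive nor an Euler system is known in general.

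Two difficulties stand in the way. The first is the torsion problem of \cite{Be}: an Eisenstein class may be congruent only to torsion classes, and these need not yield a non-split extension. The second is that congruences construct Selmer classes, whereas we want to show that there are none. We treat the first in \S\ref{s4} and the second in \S\ref{s5}.

Here is the result. Let $F$ be a CM field of degree $2d$ containing an imaginary quadratic field, let $p$ be an odd prime that splits completely in $F$, and fix $\iota:\overline\Q_p\cong\C$. Let $\pi$ be a regular algebraic cuspidal representation of $\GL_n(\mathbf A_F)$, $n\ge2$, with Galois representation $r_\pi$. We assume throughout:
\begin{enumerate}[(H1)]
\item for $v\mid p$, $\pi_v$ is an irreducible principal series and is $\iota$-ordinary;
\item the Zariski closure of the image of $r_\pi\oplus r_\pi^c$ contains $\SL_n\times\SL_n$;
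\item at least two integers are critical for $L(r_\pi,s)$.
\end{enumerate}
Theorem \ref{main} states that for every critical integer $s_0$
$$L(r_\pi,s_0)\ne0\quad\Longrightarrow\quad H^1_f(F,r_\pi(s_0))=0 .$$
The hypothesis on the left is automatic unless $s_0$ is central. Nothing is assumed about the residual representation or about the ramification of $\pi$ away from $p$. We also prove the converse under a local hypothesis. The case of Bianchi forms is Corollary \ref{bianchi}.

Put $V=r_\pi(s_0)$ and let $\partial_P$ be the boundary face of type $(1,n)$ of the locally symmetric space $X$ of $\GL_{n+1}$. We study the ordinary cohomology $D_P$ of $X$ relative to $\partial_P$, at the Hecke eigenvalues of $V\oplus1$. When $V$ has weight at least $-1$, the constant term of Eisenstein series shows that $D_P=0$ exactly when the $L$-value is non-zero (\S\ref{s6}); this is the setting of Harder and Raghuram \cite{HR,Ra}. Our task is to compare $D_P$ with the Selmer group.

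In \S\ref{s4} we show that a class in $D_P$, torsion or not, gives a Selmer class. We move the class to the boundary of $\U(n+1,n+1)$ by the degree shifting of \cite{ACC}. The vanishing theorems of \cite{CS,Ko,AHTW} then force it to lie in a family of Galois representations of full dimension. We interlace the ordinary characters in such a way that every such family contains an extension of $1$ by $V$.

In \S\ref{s5} we reverse this implication. Suppose that $D_P=0$ although there is a Selmer class. We add a prime $q$ of Kolyvagin type that detects the class. The result of \S\ref{s4} confines the support of $D_P$ at the new level to a locus that is too small for a dimension count in the style of Calegari and Geraghty \cite{CG}, so $D_P$ still vanishes. But a principal series at $q$ can be made reducible, and this forces $D_P\neq0$. To prepare for this we move $V$ in a family of tamely ramified twists, in which Selmer groups turn out to vary as freely as possible (\S\ref{s2}). These families exist only after patching. We use Scholze's ultraproduct form of patching, at a point of characteristic zero as in \cite{Pa,NT}, and Sweeting's ultraprimes \cite{Sw}.

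Hypothesis (H3) provides an Eisenstein class with algebraic coefficients. It excludes Bianchi forms of weight $2$, so we prove nothing about the conjecture of Birch and Swinnerton-Dyer. We also do not obtain the formula for the order of the Tate--Shafarevich group. Earlier results are discussed in \S\ref{compare}.

\section{Notation and Definitions}\label{s1}

\subsection{General notation}
Let $F^+$ be the maximal totally real subfield of $F$ and $c\in G_{F^+}$ a complex conjugation. Put
$$N=n+1,\qquad j_0=dN(N-1)/2,\qquad j_1=dN^2 .$$
Coefficients lie in a finite extension $E$ of $\Q_p$, with integers $\cO$, which we enlarge when necessary. The cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$. For a representation $r$ of dimension $m$ we put $r^*=(r^c)^\vee\epsilon^{1-2m}$.

\subsection{The Galois representation}\label{galrep}
The representation $r_\pi$ is constructed in \cite{HLTT,Sch}. It is de Rham with the expected weights, and it is compatible with the local Langlands correspondence up to semisimplification at all finite places \cite{Va,AHTW}. By weak admissibility, as in \cite[Theorem 2.4]{Th}, ordinarity implies that $r_\pi|_{G_v}$, $v\mid p$, has a full flag whose characters have increasing Hodge--Tate weights. By (H1) no ratio of two of them is $\epsilon$.

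Fix a Tate twist $V_0$ of $r_\pi$ such that $V_0$ and $V_0(1)$ are both critical. Then no Hodge--Tate weight of $V_0$ is zero, and the numbers $a_v$ of negative weights at $v\mid p$ satisfy
\begin{equation}\label{bal}
a_v+a_{v^c}=n .
\end{equation}
The dual $V_0^\vee$ has the same properties.

Choose a rational prime not dividing $2p$ that splits completely in $F$ and at which $\pi$ is unramified. Let $\omega$ be a quadratic character of $G_F$ that is ramified at exactly one place $v_0$ above it. Let $S$ consist of the places above a finite set of primes containing $p$ and all primes at which $F$, $\pi$ or $\omega$ ramifies. A prime $\ell\notin S$ that splits completely in $F$ is \emph{generic} for a representation if, at each $v\mid\ell$, no ratio of two Frobenius eigenvalues is $\ell$. By (H2) and the Chebotarev theorem we can fix a prime $\ell$ that is generic for $V_0\oplus1$.

\subsection{Ultraprimes}
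Fix a non-principal ultrafilter on a countable set of indices $i$; limits and ``almost all'' refer to it. Let $\Gamma\subset\Gamma^+$ be the ultrapowers of $G_F\subset G_{F^+}$. An \emph{ultraprime} is a sequence $q=(q_i)$ of primes of $F$ of degree one outside $S$. It has a Frobenius element $\varphi_q\in\Gamma$ and a generator $\sigma_q\in\Gamma$ of tame inertia. A \emph{level} is a finite $c$-stable set $Q$ of ultraprimes with $\mathrm Nq_i\to1$ in $\Z_p$. We put
$$w=2d+\#Q .$$

A function from a power of $\Gamma$ to a finite set is \emph{admissible} if it is the limit of continuous functions on the corresponding powers of $G_{F,S\cup Q_i}$. A function to a finite-dimensional $E$-space is admissible if it lands in a lattice and is admissible modulo every power of $p$. A function to a finite module over a complete Noetherian local $E$-algebra is admissible if it is so modulo every power of the maximal ideal. All our representations and cochains are admissible, and $H^*(\Gamma_Q,W)$ denotes the resulting cohomology. The same definitions apply to $\Gamma^+$.

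Poitou--Tate duality, the Euler characteristic formulas and the Chebotarev theorem pass to the limit; see \cite[\S2]{Sw} and \cite[Part 2]{LZ2}. The last of these says that, given $g\in\Gamma$ and finitely many admissible functions, there is an ultraprime $q\notin Q$ such that these functions agree at $\varphi_q$ and $g$. We then say that $q$ has Frobenius $g$. Our representations are residually unramified at $Q$. For $q\in Q$ the elements $\varphi_q$ and $\sigma_q$ therefore act by commuting operators, and local cohomology at $q$ is the Koszul cohomology of $\varphi_q-1$ and $\sigma_q-1$. We call $W$ \emph{acyclic} at a place if all its local cohomology vanishes there.

\begin{lem}\label{span}
Let $\Gamma_0$ be the common kernel of finitely many semisimple representations and additive characters of $\Gamma$, or of $\Gamma^+$. Let $W_a$ be finitely many pairwise non-isomorphic absolutely irreducible representations with infinite image, trivial on $\Gamma_0$. For each $a$ take cocycles in $W_a$ with linearly independent classes. Then the values on $\Gamma_0$ of the direct sum of all these cocycles span its target.
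\end{lem}

\begin{proof}
The quotient by $\Gamma_0$ is a compact $p$-adic Lie group whose Lie algebra is reductive and has no invariants in $W_a$. Its cohomology in $W_a$ vanishes, so restriction to $\Gamma_0$ is injective on $H^1$. If the values spanned a proper subrepresentation, the classes would be linearly dependent.
\end{proof}

\subsection{Selmer groups}\label{selmer}
Let $W$ be a representation over $K=F$ or $F^+$ with $G_v$-stable subspaces $W_v^+$ for $v\mid p$. We write $\Sel(W)$ for the classes of level $Q$ that come from $W_v^+$ at $v\mid p$ and are unramified at the other places of $S$. No condition is imposed at $Q$. The dual $W^\vee(1)$ gets the orthogonal subspaces. Adding to $Q$ a prime at which $W$ is unramified and acyclic does not change $\Sel(W)$.

Usually $W=\Hom(r_2,r_1)$, where $r_1$ and $r_2$ have full flags at $v$ and all their characters have been put in one total order. Then $W_v^+$ consists of the maps that take each character of $r_2$ to the preceding characters of $r_1$.

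We call $W$ \emph{non-exceptional} if no subquotient of $W_v^+$ is $\epsilon$ and no subquotient of $W/W_v^+$ is trivial. Suppose in addition that $W$ is acyclic at $Q$ and that $W$ and $W^\vee(1)$ have no invariants. Then
\begin{equation}\label{index}
\dim\Sel(W)-\dim\Sel(W^\vee(1))=\sum_{v\mid p}\dim W_v^+-\sum_{v\mid\infty}\dim H^0(K_v,W).
\end{equation}
For $\lambda$ near $0$ in the space of additive characters of level $Q$, the Selmer complex \cite{Ne} of $W\exp(\lambda)$ is represented by an analytic family of maps
$$\Phi_W(\lambda):\Sel(W)\longrightarrow\Sel(W^\vee(1))^\vee .$$
Thus $\Phi_W(0)=0$ and $\ker\Phi_W(\lambda)\cong\Sel(W\exp(\lambda))$, also for infinitesimal $\lambda$. The derivative $d\Phi_W$ at $0$ is given by cup product with $\lambda$.

\subsection{Eisenstein points}
An \emph{Eisenstein point} of level $Q$ is a pair
$$x=(\rho,\chi)=(V_0\,\omega\psi,\ \omega\psi\eta),$$
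where $\psi$ and $\eta$ are exponentials of elements of $H^1(\Gamma_Q,E)$ and $\eta$ is close to $1$. We put
$$r=\rho\oplus\chi,\qquad r^*=\rho^*\oplus\chi^*,\qquad V=\Hom(\chi,\rho)=V_0\eta^{-1}.$$
The point of level $\emptyset$ with $\psi=\eta=1$ is denoted $x_0$. At $v\mid p$ we order the characters of $r$ by their Hodge--Tate weights at $x_0$. We take $\eta$ so close to $1$ that they remain distinct and that $\ell$ remains generic for $r$.

An element $g\in\Gamma$ with $\epsilon(g)=1$ is \emph{separating} if the eigenvalues of $r(g)$ reduce to $-1$, those of $r^*(g)$ reduce to $1$, and each of $\rho(g)$ and $r^*(g)$ has distinct eigenvalues. It is \emph{good} if $r(g)$ also has distinct eigenvalues. Let $g_0$ be an element of inertia at $v_0$ with $\omega(g_0)=-1$. By (H2) there are $\gamma$ in the commutator subgroup of $G_F$, arbitrarily close to $1$, for which $g_0\gamma$ is good.

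We require that each pair $\{q,q^c\}\subset Q$ has a member with separating Frobenius. If these elements are all good we call $Q$ good. \emph{Adding good primes} means adding such pairs with good Frobenius, at which $x$ is unramified.

\subsection{Ordinary deformations}\label{gma}
Let $\bigoplus r_a$ be a sum of pairwise non-isomorphic absolutely irreducible representations of $\Gamma$, whose constituents at each $v\mid p$ are distinct characters, given in some order. Let $B$ be a reduced complete Noetherian local $E$-algebra with residue field $E$. An \emph{ordinary deformation} over $B$ is a pseudocharacter $\Theta:\Gamma\to B$ lifting the trace, with lifts $\delta_{v,1},\delta_{v,2},\dots$ of these characters such that
\begin{equation}\label{ord}
\Theta\Big(\gamma\,\big(g_1-\delta_{v,1}(g_1)\big)\big(g_2-\delta_{v,2}(g_2)\big)\cdots\Big)=0\qquad(\gamma\in\Gamma,\ g_1,g_2,\ldots\in G_v).
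\end{equation}
By \cite[Theorem 1.4.4]{BC}, $B[\Gamma]/\ker\Theta$ is a generalized matrix algebra. Its entries lie in finite $B$-submodules $B_{ab}$ of the total ring of fractions, and the pairings $B_{ab}\times B_{ba}\to\fm_B$, $a\ne b$, are non-degenerate. Put $B'_{ab}=\sum_{l\neq a,b}B_{al}B_{lb}$.

\begin{lem}\label{ribet}
Let $a\neq b$ and $W=\Hom(r_b,r_a)$. Let $B\to B_1$ be a local homomorphism over which $\Theta$ is a sum of deformations of all the $r_l$. Then there is a cocycle with values in $W_{B_1}\otimes_B(B_{ab}/B'_{ab})$ that satisfies the Selmer conditions at $p$ and has non-zero class under every non-zero $B$-linear map $B_{ab}/B'_{ab}\to E$. If all classes in $H^1(F_v,W)$ are unramified for $v\in S$, $v\nmid p$, then $B_{ab}/B'_{ab}$ is generated by $\dim\Sel(W)$ elements.
\end{lem}

\begin{proof}
The cocycle is that of \cite[Theorem 1.5.5]{BC}. It is admissible because its products with generators of $B_{ba}$ are given by $\Theta$. By \eqref{ord}, every module over $B[\Gamma]/\ker\Theta$ has a filtration on whose graded pieces $G_v$ acts by $\delta_{v,1},\delta_{v,2},\dots$ in this order. The filtration is functorial and exact because the characters are distinct modulo $\fm_B$. This gives the conditions at $p$. The last claim follows from Nakayama's lemma.
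\end{proof}

\section{Selmer groups in tame families}\label{s2}

In this section $x$ is an Eisenstein point of good level $Q$.

\subsection{Tame twists move Selmer groups freely}

\begin{lem}\label{versal}
Let $W_1,\dots,W_h$ be absolutely irreducible non-exceptional representations over $K=F$ or $F^+$, acyclic at $Q$. Assume that the $2h$ representations $W_a$, $W_a^\vee(1)$ have infinite image and are pairwise non-isomorphic, and that $g$ and $cgc$ have no eigenvalue $1$ on them when $g$ is good. After adding good primes, $(d\Phi_{W_a})_a$ maps the space of $\lambda$ that are trivial at all places of $S$ onto
$$\bigoplus_a\Hom\big(\Sel(W_a),\Sel(W_a^\vee(1))^\vee\big).$$
\end{lem}

\begin{proof}
Let $z=\sum\xi_\alpha\otimes\xi'_\alpha$ be a non-zero element of $\bigoplus_a\Sel(W_a)\otimes\Sel(W_a^\vee(1))$ that is orthogonal to the image. It suffices to add primes so that it no longer is.

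At $q\in Q$ write $\xi_\alpha=dm_\alpha$. Then $\sum m_\alpha\cup\xi'_\alpha$ trivializes $\sum\xi_\alpha\cup\xi'_\alpha$ at $q$, so $z$ defines a class in the $H^2$ of $E(1)$ relative to $Q$. Its local components at $S$ vanish because the Selmer conditions are orthogonal. Its Poitou--Tate pairing with $\lambda$ is the pairing of $z$ with $d\Phi(\lambda)$. So $z$ is orthogonal to the image if and only if there is a cochain $\kappa$ with
$$d\kappa=\sum\xi_\alpha\cup\xi'_\alpha,\qquad\kappa=\sum m_\alpha\cup\xi'_\alpha\ \text{ at each }q\in Q .$$
Fix such a cochain $\kappa_0$. Let $\Gamma_0\subset\Gamma$ be the common kernel of $r$, $r^*$, $\epsilon$ and the $W_a$. For $\gamma_1,\gamma_2\in\Gamma_0$ we have
$$\kappa_0([\gamma_1,\gamma_2])=\sum\big(\langle\xi_\alpha(\gamma_2),\xi'_\alpha(\gamma_1)\rangle-\langle\xi_\alpha(\gamma_1),\xi'_\alpha(\gamma_2)\rangle\big).$$
By Lemma \ref{span} this is non-zero for some commutator $\gamma=[\gamma_1,\gamma_2]$.

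Take $g$ good and add primes with Frobenius $g$ and $g\gamma$, where we include $\kappa_0$ and a basis of the cocycles in $E(1)$ among the functions to be matched. Suppose that $\kappa$ exists at the new level. Then $\kappa-\kappa_0$ is a cocycle unramified at the new primes, so it has level $Q$. All cocycles in question vanish on $\gamma$. The conditions at the two new primes give
$$\kappa(g)=\sum\langle(g-1)^{-1}\xi_\alpha(g),\xi'_\alpha(g)\rangle=\kappa(g\gamma)=\kappa(g)+\kappa_0(\gamma),$$
a contradiction.
\end{proof}

\subsection{Taylor--Wiles primes}
Consider the condition
\begin{enumerate}
\item[(TW)] no non-zero class in $H^1(\Gamma_Q,\ad\rho(1))$ is trivial at all $q\in Q$.
\end{enumerate}
It persists when $Q$ is enlarged. It can be achieved by adding good primes: by Lemma \ref{span} the values of a non-zero class on $\Gamma_0$ span a non-zero subrepresentation, and no such subrepresentation lies in $(g-1)\ad\rho$ for good $g$.

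\begin{lem}\label{dim}
Let $x$ be an Eisenstein point of any level satisfying \textup{(TW)}. Then $\dim H^1(\Gamma_Q,E)=w-d+1$. For an ordinary deformation $\rho_B$ of $\rho$ there are $nw-nd+1$ elements of $\fm_B$ modulo whose radical $\rho_B$ is constant.
\end{lem}

\begin{proof}
The dual Selmer groups that occur below vanish by (TW), as $E\subset\ad\rho$ is a summand. The Greenberg--Wiles formula gives $\dim H^1(\Gamma_Q,E)=1+2d+\#Q-d$.

For $v\in S$, $v\nmid p$, the framed deformation ring of $\rho|_{G_v}$ has dimension $n^2$ \cite[\S1.3]{BLGGT}, so the versal ring has dimension $h_v=\dim H^0(F_v,\ad\rho)$. Modulo the radical of $\sum h_v$ elements, $\rho_B$ is therefore constant at these places. The ideal of this quotient that makes $\rho_B$ constant needs at most as many generators as the dimension of the space of classes in $H^1(\Gamma_Q,\ad\rho)$ that are trivial at these $v$ and come from the Borel subalgebra at $p$. The Borel subalgebra has no $H^2$, by \S\ref{galrep}. Each $q\in Q$ contributes $n$, because $\rho(\varphi_q)$ has distinct eigenvalues. So that dimension is at most
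$$1+dn(n+1)+n\#Q-dn^2-\sum h_v=nw-nd+1-\sum h_v .\qedhere$$
\end{proof}

We denote the sum of the two numbers in the lemma by
\begin{equation}\label{y}
y=Nw-Nd+2 .
\end{equation}

\subsection{Interlacing}
Let $\prec_0$ be the order on the characters of $r\oplus r^*$ at $v\mid p$ that takes them alternately from $r^*$ and from $r$, starting with $r^*$. By \eqref{bal}, $\chi^*$ immediately precedes $\chi$. Let $\prec_1$ be obtained by exchanging $\chi^*$ and $\chi$ at one pair of places $v,v^c$.

\begin{lem}\label{asai}
After changing $\psi$ and adding good primes, $x$ satisfies:
\begin{enumerate}
\item[(A)] The $2N$ characters of $r\oplus r^*$ at each $v\mid p$ are distinct, and $\ell$ is generic for $r\oplus r^*$. The representation $\Hom(r^*,r)$ and its dual are acyclic at $v\in S$, $v\nmid p$. We have $\Sel(\Hom(r^*,r))=0$ for $\prec_0$, and $\dim\Sel(\Hom(\chi,\chi^*))=d-1$ for $\prec_1$.
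\end{enumerate}
This persists when primes with separating Frobenius are added.
\end{lem}

\begin{proof}
Multiplying $\psi$ by a large power of $\epsilon^{p-1}$ gives the local statements. It also makes Lemma \ref{versal} applicable over $F^+$ to the seven representations below, which are irreducible by (H2). We list them with the value of \eqref{index}:
\begin{itemize}
\item the two extensions of $\Hom(\rho^*,\rho)$, for $\prec_0$: $dn(n-1)/2-dn(n\mp1)/2\le0$;
\item the induction of $\Hom(\chi^*,\rho)$, for $\prec_0$: $\sum a_v-nd=0$;
\item the two extensions of $\Hom(\chi^*,\chi)$, for $\prec_0$: $0$ and $-d$;
\item the two extensions of $\Hom(\chi,\chi^*)$, for $\prec_1$: $d-1$ and $-1$.
\end{itemize}
Multiplying $\psi$ by $\exp(\lambda)$, with $\lambda$ a character of $\Gamma^+$, twists them by $\exp(\pm2\lambda)$. By Lemma \ref{versal} there are small $\lambda$ for which all seven maps $\Phi$ have maximal rank. As $\Hom(\rho^*,\chi)$ is conjugate to $\Hom(\chi^*,\rho)$, this gives (A). A separating element has no eigenvalue $1$ on $\Hom(r^*,r)$, which gives the last claim.
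\end{proof}

\section{Ordinary cohomology at a point}\label{s3}

\subsection{The set-up}\label{setup}
Let $G$ be $\GL_m$ over $F$, the quasi-split group $\U(m,m)$ over $F^+$, or a product of such groups, and let $T$ be the diagonal torus. At the index $i$ we use the following tame level. At $v\in S$, $v\nmid p$, we fix principal congruence subgroups, neat and so small that $\pi$ and $\omega$ have invariants. At $q_i$, $q\in Q$, we take the kernel of the map from the Iwahori subgroup to the $p$-part $\Delta_{q_i}$ of the torus over the residue field. Elsewhere the level is hyperspecial.

Let $X\subset\overline X$ be the locally symmetric space and its Borel--Serre compactification, and let $\Omega$ be a locally closed union of strata. We write $\cA_i(\Omega)$ for the ordinary part of $R\Gamma_c(\Omega,E/\cO)$, in the limit over the levels $\mathrm{Iw}(b,b)$ at $p$ \cite[\S5.2]{ACC}. The following \emph{Hecke operators} act on it:
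\begin{itemize}
\item the torus at $p$, which gives characters $\delta_{v,1},\delta_{v,2},\dots$ of $G_v$ as in \cite[\S5]{ACC};
\item the diamond operators in $\Delta_{q_i}$;
\item for $v\notin S$ of degree one and $\gamma$ in the Weil group at $v$, the coefficients of the polynomial $P_{v,\gamma}$ over the integral Bernstein centre that interpolates the characteristic polynomial of $\gamma$ \cite{HM,He}.
\end{itemize}
The roots of $P_{q_i,\sigma_{q_i}}$ are diamond operators. Let $R$ be the power series ring over $\cO$ on generators of the pro-$p$ part of the compact torus at $p$ and of the groups $\Delta_q$. We call these the \emph{weight variables}. For $\GL_N$ and for $\U(N,N)$ there are $Nw$ of them. Using injective resolutions, we take $\cA_i(\Omega)$ to be a complex of Hecke modules whose terms are injective over the quotient of $R$ that acts at the index $i$.

A \emph{point} $x$ of $G$ is a sequence of systems of values for the Hecke operators in $\cO/p^{\nu_i}$, with $\nu_i\to\infty$. An Eisenstein point gives a point of $\GL_N$ once the eigenvalues of each $r(\sigma_q)$ are ordered. Statements about it are meant for all such orderings.

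Localize $\cA_i(\Omega)$ at the maximal ideal given by $x$, and let $\cA(\Omega)$ be the $\fm_R$-power torsion in the ultraproduct. It is a complex of injective $R$-modules. A \emph{frame} $\tau$ is a finite list of elements $z-x(z)$, where $z$ runs through the weight variables and $e$ further sequences of Hecke operators. Writing $K$ for Koszul cochain complexes, put
$$A=E[[\tau]],\qquad D(\Omega)=\varinjlim_a R\Hom_\cO\big(E,K(\tau^a;\cA(\Omega))\big).$$
This is a derived generalized eigenspace. It is a bounded complex over $A$ whose cohomology is $\fm_A$-power torsion, and open-closed decompositions of $\Omega$ give exact triangles. We do not know that it has any finiteness property, and none will be used.

\begin{lem}\label{bounded}
Put $D=D(\Omega)$ and $K=K(\tau;\cA(\Omega))$. Then $\Ext^j_A(E,D)=0$ if and only if one power of $p$ kills $H^j(K[p^\nu])$ for all $\nu$. If $p^{\nu-1}$ kills $H^*(K[p^\nu])$ for a single $\nu$, then $D=0$. In particular, if $D=0$ at $x$ then $D=0$ at all points close enough to $x$.
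\end{lem}

\begin{proof}
The groups $H^j(K[p^\nu])$ are ultraproducts. By countable saturation their $\varprojlim^1$ vanishes, so $\Ext^j_A(E,D)=(\varprojlim H^j(K[p^\nu]))[1/p]$. The group $H^j(K[p^\nu])$ is an extension of $H^j(K)[p^\nu]$ by $H^{j-1}(K)/p^\nu$. If the exponents are unbounded, it follows that for every $\nu$ there is a class of exact order $p^\nu$, and saturation gives a compatible system of such classes. This proves the first claim. The hypothesis of the second implies that $p^{\nu-1}$ kills the torsion module $H^*(K)$. Finally, $K[p^\nu]$ depends only on $x$ modulo $p^\nu$.
\end{proof}

We say that $D$ is \emph{bounded by $b$} if $\Ext^j_A(E,D)=0$ for $j>b+e$. The Koszul complex of $D$ on $h$ elements is then bounded by $b+h$. The next lemma is our form of the dimension count of \cite{CG}.

\begin{lem}\label{count}
Let $\dim A=Nw+e$, and let $D$ be a bounded complex with $\fm_A$-power torsion cohomology that is bounded by $b$. Let $f\in A$, and let $I$ be an ideal with $\dim A/I\le Nw-h$, $h\ge0$, such that a power of $fI$ kills $H^*(D)$. Then a power of $f$ kills $H^j(D)$ for $j>b-h$.
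\end{lem}

\begin{proof}
The terms of a minimal injective resolution of $D$ are sums of copies of the injective hull of $E$, so they vanish in degrees above $b+e$. We may assume $I\ne A$. Choose a regular sequence $\mathbf f$ of length $h+e$ in a high power of $I$, and work modulo modules killed by a power of $f$. If $H^j(D)$ is the highest non-zero cohomology, then $\Ext_A^{j+h+e}(A/\mathbf f,D)\cong H^j(D)$. Hence $j+h\le b$.
\end{proof}

\subsection{Boundary strata and vanishing}
We recall two known results. Let $M$ be the Levi factor of a standard parabolic subgroup of $G$. At a place above $p$ it is a product of diagonal blocks. A \emph{shuffle} is an order, at each such place, on the characters $\delta$ of all the blocks that preserves the order within each block. Its \emph{shift} $s$ is the total number of pairs in which a character of an earlier block precedes one of a later block. For unitary $G$ the places are those of $F^+$, and the Siegel Levi $\GL_m$ has blocks $(r^*,r)$.

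\begin{prop}\label{strata}
Let $\Omega$ be a locally closed union of strata for $M$, and $\wt\Omega$ the corresponding union of strata for $G$. Then $\cA_i(\wt\Omega)$ carries the Hecke operators of $M$ away from $p$. It has a filtration, natural in $\Omega$ and indexed by the shuffles, whose graded pieces are non-empty sums of boundedly many copies of $\cA_i(\Omega)[-s]$. Away from $p$ the Hecke action is that of parabolic induction, and at $p$ it is given by the shuffle.
\end{prop}

Here and below we suppress the Tate twists that normalize parabolic induction. At infinite level the cochains of $\wt\Omega$ are induced from those of $\Omega$, and the filtration is the Bruhat filtration. See \cite[\S\S5.3--5.4]{ACC} for the Siegel parabolic, and \cite{Hau,Hey} for the local computation in general. The operators of $M$ are integral of bounded degree over those of $G$. So, for large frames, $D(\wt\Omega)$ is a direct sum over the eigenvalues of $M$ away from $p$. Its graded pieces are sums of the complexes $D(\Omega)[-s]$ at the points of $M$ above $x$.

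\begin{thm}[{\cite[\S2.2]{AHTW}}]\label{vanish}
Let $G=\U(m,m)$, $m\ge2$. There is a Hecke operator $T_\ell$ at $\ell$, non-zero at every point for which $\ell$ is generic, such that a fixed power of $T_\ell$ kills $H^j(X,\cO/p^\nu)$ for $j<dm^2$ and $H^j_c(X,\cO/p^\nu)$ for $j>dm^2$. The power is independent of $\nu$ and of the level away from $\ell$.
\end{thm}

By the Hochschild--Serre spectral sequence and duality, the same holds for the local systems coming from finite $R$-modules. So at a point for which $\ell$ is generic,
\begin{equation}\label{CS}
H^j(D(\overline X))=0\ \text{ for }j<dm^2,\qquad D(X)\text{ is bounded by }dm^2 .
\end{equation}
The group $\U(1,1)$ will occur only at points whose residual representation is a twist of $\omega\oplus\omega^c\epsilon^a$. By the choice of $\omega$ there is a prime congruent to $1$ modulo $p$, split in $F$, with $\omega\omega^c=-1$ at all places above it. At these points the required vanishing is therefore given by \cite[Theorem 1.3]{Ko}.

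\subsection{Galois representations attached to torsion classes}
From now on we consider only points for which $\ell$ is generic and whose unramified eigenvalues are those of a sum of Tate twists of distinct members of $\rho,\chi,\chi^*,\rho^*$. The points of Levi subgroups that contribute to them are of the same kind.

\begin{prop}\label{galois}
Let $G=\GL_m$ or $\U(m,m)$. The complexes $D(\Omega)$ do not depend on the frame once it is large. Let $B$ be the quotient of $A$ by the radical of the annihilator of all $H^*(D(\Omega))$. If $B\ne0$, there is a pseudocharacter $\Theta:\Gamma\to B$ with characteristic polynomials $P_{v,\gamma}$ that satisfies \eqref{ord}. In the unitary case $\Theta^c=\Theta^\vee\epsilon^{1-2m}$.
\end{prop}

\begin{proof}
First fix $i$. We allow ourselves to multiply modules by a power of $T_\ell$ and to divide Hecke algebras by a nilpotent ideal, with exponents independent of $i$. In this sense the Hecke algebra of each $H^j(\cA_i(\Omega))$ carries a determinant with characteristic polynomials $P_{v,\gamma}$. For $\GL_m$ this is the theorem of Scholze and Hevesi \cite[Theorem 1.6]{He}, which has no condition on the maximal ideal.

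For $\U(m,m)$, Proposition \ref{strata} and induction deal with the boundary, and Theorem \ref{vanish} leaves only $H_c^{dm^2}$. By the same theorem the Pontryagin dual of this group is torsion-free over the Iwasawa algebra at $p$. By Hida's control theorem it is then governed by cohomology with algebraic coefficients in characteristic zero. By \cite{Fr,Sh} that cohomology has a filtration of bounded length with semisimple graded pieces, whose eigenvalues come from sums of twists of regular algebraic cuspidal representations of general linear groups. As in \S\ref{galrep}, their Galois representations have the right local polynomials and are ordinary. Gluing them gives a conjugate self-dual determinant that satisfies \eqref{ord}.

The pseudodeformation rings of $G_{F,S\cup Q_i}$ have a bounded number of generators \cite[\S2]{NT}. So a large frame gives surjections from $\cO[[\tau]]$ onto all these Hecke algebras. Let $J$ be the ideal of elements that, for every $a$, lie in the kernel modulo $\fm^a$ for almost all $i$. The cohomology of each $K(\tau^a;\cA(\Omega))[p^\nu]$ is killed by an open ideal. Hence a fixed power of $J$ kills it, up to $T_\ell$, and kills $H^*(D(\Omega))$. The determinants converge to one over $\cO[[\tau]]/J$, and this gives $\Theta$. Any further operator is a power series in $\tau$ up to nilpotents, so enlarging the frame either leaves $D$ unchanged or makes it zero.

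It remains to prove \eqref{ord} over the reduction of $A/JA$. This can be checked on irreducible components. The boundary is covered by induction and $\GL_1$ by class field theory. This leaves the image of $H^j_c\to H^j$ for $\GL_m$, $m\ge2$. Twist by a large power of $\epsilon^{p-1}$, so that $\ell$ is generic for $\Theta+\Theta^*$ at our point and no character $\delta$ of the block $\Theta^*$ occurs in $\Theta$ there. Since $p$ splits completely, there is a shuffle with shift $dm^2-1-j$. The Bruhat filtration for the Siegel parabolic is exact on cohomology \cite[\S5.3]{ACC}. So our image is a subquotient of $H^{dm^2-1}$ of the boundary for $\U(m,m)$, which embeds in $H^{dm^2}_c$ by Theorem \ref{vanish}. Thus $\Theta+\Theta^*$ satisfies \eqref{ord} for the shuffle. As the ring is reduced, the product in \eqref{ord} lies in $\ker\Theta$. The factors belonging to $\Theta^*$ generate the unit ideal in the image of the group algebra of $G_v$ modulo $\ker\Theta$, so they can be omitted.
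\end{proof}

At an Eisenstein point, and at the points of $\U(N,N)$ obtained from one satisfying (A), $\Theta$ is an ordinary deformation. A reduced quotient of $B$ on which $\Theta$ is constant equals $E$, because all Hecke operators are then constant. So if (TW) holds, Lemma \ref{dim} shows:
\begin{equation}\label{small}
\text{a reduced quotient of $B$ on which $\Theta$ splits completely has dimension at most $y$.}
\end{equation}

\subsection{Twisting and change of level}
Let $G=\GL_m$. Multiplication by $\psi\circ\det$ identifies the complexes $D$ at a point and at its twist by $\psi$, whenever $\psi$ is a power of $\epsilon$ times an exponential.

\begin{lem}\label{level}
Let $x$ be a point of level $Q$, and let $D$ and $D^+$ be its complexes for $\Omega$ at the levels $Q$ and $Q\cup\{q,q^c\}$. Let $\mathbf s$ be the weight variables at $q$ and $q^c$. Then $H^j(D)$ is a summand of $H^j(K(\mathbf s;D^+))$. If $H^j(D)=0$, then $H^j(K(\mathbf s;D^+))$ is killed by a power of the product of the discriminants of $P_{q,\varphi_q}$ and $P_{q^c,\varphi_{q^c}}$. If this product is non-zero at $x$, then $D$ and $D^+$ are both zero or have the same lowest non-zero degree.
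\end{lem}

\begin{proof}
The complex $K(\mathbf s;D^+)$ is the one of Iwahori level. As $\mathrm Nq_i\to1$, each of the two Iwahori--Hecke algebras acts through $E[\Z^m\rtimes S_m]$, and the invariants of $S_m\times S_m$ give $H^*(D)$. After inverting the discriminant, $E[\Z^m\rtimes S_m]$ is a matrix algebra over its centre and is generated, as an ideal, by the idempotent of $S_m$. For the last claim, note that taking a Koszul complex does not change the lowest non-zero degree of a torsion complex.
\end{proof}

\subsection{The relative complex}
Let $G=\GL_N$ and let $x$ be an Eisenstein point. Let $\partial_P$ and $\partial_{P'}$ be the open strata of the parabolic subgroups of type $(1,n)$ and $(n,1)$. Since $\rho$ is irreducible, Propositions \ref{strata} and \ref{galois} show that $D$ vanishes on all other boundary strata. Put
$$D_P=D(X\cup\partial_{P'}),\qquad D_{P'}=D(X\cup\partial_P).$$
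There is an exact triangle $D_P\to D(\overline X)\to D(\partial_P)$, and likewise for $P'$.

\begin{lem}\label{boundary}
The complexes $D(\partial_P)$ and $D(\partial_{P'})$ are non-zero and have no cohomology in degrees below $j_0$.
\end{lem}

\begin{proof}
Only the Levi point $(\chi,\rho)$, respectively $(\rho,\chi)$, contributes. It does so through a single shuffle, whose shift is $nd$ by \eqref{bal}. The space for $\GL_1$ is a union of tori on which $\chi$ occurs in degree $0$. By the K\"unneth formula it suffices to show that the complex of $\GL_n$ at $\rho$ is non-zero and vanishes below degree $j_0-nd=dn(n-1)/2$. Twisting and Lemma \ref{level} reduce this to level $\emptyset$ and the point given by $\pi$. There it follows from Hida's control theorem and \cite{Fr}, since $\pi$ is ordinary and cuspidal cohomology begins in degree $dn(n-1)/2$.
\end{proof}

\begin{lem}\label{duality}
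If $H^j(D_P)=0$ for $j<j_0+a$, then $D_P$ is bounded by $j_0+Nd-1-a$.
\end{lem}

\begin{proof}
The manifold $X$ is orientable of dimension $2j_0+Nd-1$. Poincar\'e duality pairs cochains relative to $\partial_P$ with cochains relative to $\partial_{P'}$, inverting double cosets and the weight. The automorphism $g\mapsto{}^tg^{-1}$ exchanges the two faces and undoes both inversions. It replaces Iwahori subgroups by their opposites. At $p$ this does not change ordinary parts, and at $Q$ it only reverses the order of the diamond operators. Koszul complexes are self-dual, so the group $H^j(K[p^\nu])$ of Lemma \ref{bounded} is, at almost every index, dual to the corresponding group in degree $2j_0+Nd-1+e-j$. Now apply that lemma.
\end{proof}

\section{The torsion problem}\label{s4}

We show that classes in $D_P$ give Selmer classes. We use two further conditions on an Eisenstein point:
\begin{enumerate}
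\item[(L)] all classes in $H^1(F_v,V)$ are unramified for $v\in S$, $v\nmid p$;
\item[(R)] every ordinary deformation of $r$ is a sum $\rho_B\oplus\chi_B$.
\end{enumerate}

\begin{thm}\label{torsion}
Let $x$ be an Eisenstein point satisfying \textup{(TW)}, \textup{(A)} and \textup{(R)}, and let $B$ be the ring of Proposition \ref{galois} for $\GL_N$. Then $H^j(D_P)=0$ for $j<j_0$. Moreover there are a finite $B$-module $M$ and a cocycle with values in $V_B\otimes_BM$ such that:
\begin{enumerate}[(i)]
\item the cocycle satisfies the Selmer conditions at $p$ and has non-zero class under every non-zero $B$-linear map $M\to E$;
\item a power of $\Ann M$ kills $H^{j_0}(D_P)$.
\end{enumerate}
\end{thm}

\begin{proof}
A tilde denotes objects for $\U(N,N)$. The \emph{diagram} of a shuffle of $(r^*,r)$ is the set of pairs, at all $d$ places, in which a character of $r$ precedes one of $r^*$. The shift is $j_1$ minus its size. The diagram of $\prec_0$ consists of $d$ staircases and has size $j_0$, and that of $\prec_1$ has size $j_0+1$.

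Fix $j$ with $0\le j\le j_0$. If $j=j_0$ take the shuffle $\prec_1$. If $j<j_0$ take one whose diagram has size $j+1$ and is contained in that of $\prec_0$. This gives a point of $\U(N,N)$ with representation $r\oplus r^*$. Its characters at $p$ are distinct, so by \eqref{ord} no other shuffle contributes to the part of the Siegel stratum belonging to $r$. By Proposition \ref{strata},
\begin{equation}\label{shift}
H^j(D(\Omega))\ \text{ is a summand of }\ H^{j_1-1}(\wt D(\wt\Omega)),\ \text{ naturally in }\Omega .
\end{equation}

\emph{Step 1: the components of $\wt B$.} Number $\rho,\chi,\chi^*,\rho^*$ as $1,2,3,4$. By (A) and Lemma \ref{ribet} we have $\wt B_{ab}=\wt B'_{ab}$ for $a\le2<b$, except possibly for $(a,b)=(2,3)$ when $j=j_0$. In particular
$$\wt B_{13}=\wt B_{12}\wt B_{23}+\wt B_{14}\wt B_{43},\qquad\wt B_{14}=\wt B_{12}\wt B_{24}+\wt B_{13}\wt B_{34}.$$
Substituting each equation in the other and applying Nakayama's lemma gives
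\begin{equation}\label{key}
\wt B_{13}=\wt B_{12}\wt B_{23},\qquad\wt B_{14}=\wt B_{12}\wt B_{24}.
\end{equation}
The same holds for the matrix algebra of any reduced quotient of $\wt B$.

If $j<j_0$, the other two equations give $\wt B_{23}=\wt B_{24}=0$ in the same way. Then $\wt\Theta$ is the sum of a deformation of $r$ and its conjugate dual. By (R) it splits completely, so $\dim\wt B\le y<Nw$ by \eqref{small}.

If $j=j_0$, consider a component on which $\wt B_{12}$ vanishes. By \eqref{key} and conjugate self-duality, deformations of $\rho$ and $\rho^*$ split off there. By (A), the Selmer groups of $\Hom(\chi^*,\chi)$ and $\Hom(\chi,\chi^*)$ for $\prec_1$ have dimensions at most $2$ and $d-1$. So $\wt\Theta$ splits completely modulo an ideal with $2(d-1)$ generators. The component therefore has dimension at most
$$y+2(d-1)=Nw-(n-1)d<Nw .$$

\emph{Step 2: the boundary.} Let $f=1$ if $j<j_0$, and let $f\in\Ann\wt B_{12}$ if $j=j_0$. By Step 1, $f$ vanishes on every component of $\wt B$ of dimension at least $Nw$. By \eqref{CS} and Lemma \ref{count}, a power of $f$ kills $H^{j_1}(\wt D(\wt X))$. By \eqref{CS} again, $H^{j_1-1}$ of the whole boundary $\partial\wt X$ embeds in this group. Hence
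\begin{equation}\label{kill}
\text{a power of $f$ kills }H^{j_1-1}(\wt D(\partial\wt X)).
\end{equation}

\emph{Step 3: degrees $j<j_0$.} The Siegel stratum is open in $\partial\wt X$. By \eqref{shift} the map $H^j(D(X))\to H^j(D(\overline X))$ factors through the group in \eqref{kill}, so it is zero. By Lemma \ref{boundary} it is an isomorphism, and both sides equal $H^j(D_P)$. So $H^j(D_P)=0$.

\emph{Step 4: degree $j_0$.} Let $Z$ be the open stratum of $\partial\wt X$ with Levi factor $\GL_1\times\U(n,n)$. We claim that $H^{j_1}(\wt D(Z))=0$. At a contributing Levi point the two outer blocks carry $\chi$ and $\chi^*$. These are adjacent for $\prec_1$, so each of the other $2n$ characters adds exactly $1$ to the shift at each place. The shift is thus at most $(2n+1)d$. The space for $\GL_1$ has dimension $d-1$. By Theorem \ref{vanish} for $\U(n,n)$, $\wt D(Z)$ is bounded by
$$(d-1)+dn^2+(2n+1)d=j_1+d-1 .$$
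On its support, deformations of $\chi$ and $\chi^*$ split off. By \eqref{key}, $\wt\Theta$ splits completely there, so the support has dimension at most $y\le Nw-d$. Lemma \ref{count} proves the claim.

The parabolic subgroup of $Z$ meets the Siegel parabolic in the one with blocks of sizes $(1,n,n,1)$, which induces $P'$ on $\GL_N$. So for $\Omega=X\cup\partial_{P'}$ the set $\wt\Omega\cup Z$ is open in $\partial\wt X$, and $\wt\Omega$ is closed in it. By the claim, $H^{j_1-1}(\wt D(\wt\Omega\cup Z))$ maps onto $H^{j_1-1}(\wt D(\wt\Omega))$. Its map to the cohomology of the closed Siegel stratum factors through the group in \eqref{kill}. By \eqref{shift}, a power of $f$ kills the image of $H^{j_0}(D_P)\to H^{j_0}(D(\overline X))$. This map is injective by Lemma \ref{boundary}.

By \eqref{shift} and its analogues in the other degrees, $B$ is a $\wt B$-algebra. Put $M=\wt B_{12}\otimes_{\wt B}B$. Its support is the zero set of $\Ann\wt B_{12}$, which gives (ii). By (R), $\wt\Theta$ splits completely over $B$, so \eqref{key} shows that $\wt B'_{12}$ maps to zero in $M$. Lemma \ref{ribet} now gives (i).
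\end{proof}

\begin{cor}\label{lower}
Let $x$ be an Eisenstein point of good level. If $V$ satisfies \textup{(L)} and $\Sel(V)=0$, then $D_P=0$. If the same holds for $V^\vee$, then $D_{P'}=0$.
\end{cor}

\begin{proof}
Twisting and adding good primes change neither the hypothesis nor, by Lemma \ref{level}, the conclusion. So we may assume (TW) and (A). Lemma \ref{ribet} gives (R), and $M=0$ in Theorem \ref{torsion}. Hence $H^j(D_P)=0$ for $j\le j_0$, and $D_P$ is bounded by $j_0+Nd-2$ by Lemma \ref{duality}. Since $\dim B\le y=Nw-(Nd-2)$, Lemma \ref{count} gives $H^j(D_P)=0$ for $j>j_0$. The outer automorphism of $\GL_N$ exchanges $P$ and $P'$ and takes $x$ to a Tate twist of $(\rho^\vee,\chi^{-1})$. This gives the second claim.
\end{proof}

\section{From Selmer classes to cohomology classes}\label{s5}

\begin{thm}\label{upper}
Assume that $V_0$ is non-exceptional. If $D_P=0$ at $x_0$, then $\Sel(V_0)=0$.
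\end{thm}

For the rest of this section we suppose that $D_P=0$ at $x_0$ and that $\Sel(V_0)\ne0$.

\subsection{Moving the point}

\begin{lem}\label{move}
There are an Eisenstein point $x$ of good level $Q$, with $D_P=0$ and satisfying \textup{(TW)} and \textup{(A)}, and a separating element $g$, such that:
\begin{enumerate}[(a)]
\item $V$ and $V^\vee$ are non-exceptional, and are acyclic at $v\in S$, $v\nmid p$;
\item $\Sel(V)=E\xi$ and $\Sel(V^\vee(1))=E\xi'$ are lines, and $\Sel(V^\vee)=0$;
\item $1$ is an eigenvalue of $g$ on $V$, $\xi(g)\notin(g-1)V$, and $\xi'(g)\notin(g-1)V^\vee$;
\item the linear forms $d\Phi_V$ and $\lambda\mapsto\lambda(g)$ on $H^1(\Gamma_Q,E)$ are independent.
\end{enumerate}
\end{lem}

\begin{proof}
We repeatedly add good primes and change $\chi$ so as to replace $V$ by $V\exp(\lambda)$, with $\lambda$ small. By Lemmas \ref{bounded} and \ref{level} this preserves $D_P=0$. By \eqref{bal} and \eqref{index}, the matrices $\Phi_V$ and $\Phi_{V^\vee}$ are square.

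The space of $\lambda$ has dimension at least $2$, so the zero set of $\det\Phi_V$ has positive dimension at $0$. Moving along it, we make $V$, $V(1)$, $V^\vee$, $V^\vee(1)$ pairwise non-isomorphic; this excludes only finitely many $\lambda$.

By Lemma \ref{versal} we may now assume that $\det\Phi_V$ is not identically zero on the space $H$ of $\lambda$ trivial at $S$. It therefore has zeros in $H\oplus E\log\epsilon$, arbitrarily close to $0$, that are not in $H$. Moving to one of them gives (a), and still $\Sel(V)\ne0$.

Next apply Lemma \ref{versal} to $V$ and $V^\vee$, and arrange (TW). Add one more good pair, with inertia generators $\sigma$ and $\sigma'$. By Lemma \ref{dim} this raises $\dim H^1(\Gamma_Q,E)$ by $2$, so
$$\lambda\longmapsto\big(\Phi_V(\lambda),\ \Phi_{V^\vee}(-\lambda),\ \lambda(\sigma),\ \lambda(\sigma')\big)$$
is a submersion at $0$. Take a good element $g_0\gamma$ with $\gamma$ a product of commutators very close to $1$, and let $\alpha$ be an eigenvalue of $\gamma$ on $V$. Move to a $\lambda$ at which $\Phi_V$ has corank one, $\Phi_{V^\vee}$ is invertible, $\exp\lambda(\sigma)=\alpha^{-1}$ and $\lambda(\sigma')=0$. Then (b) holds. The element $g=g_0\gamma\sigma$ is separating and has eigenvalue $1$ on $V$. Since $\lambda(g)=\lambda(\sigma)$ for all $\lambda$, and the map above is still a submersion, (d) holds.

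By Lemma \ref{span} we obtain (c) on multiplying $g$ by an element of the common kernel of $r$, $r^*$, $\epsilon$ and all $\lambda$. Finally we apply Lemma \ref{asai}, which does not change $V$.
\end{proof}

\subsection{A Kolyvagin prime}
Fix $x$, $Q$ and $g$ as in Lemma \ref{move}. Choose $\gamma\in G_F$ with $\epsilon(\gamma)$ of infinite order. For $k\ge1$ let $q^{(k)}$ be an ultraprime with Frobenius $g_k=g\gamma^{k!}$. Its norm tends to a limit different from $1$, and these limits tend to $1$ as $k\to\infty$.

In this subsection we use the product ultrafilter on pairs $(k,i)$, in which one takes the limit first in $i$ and then in $k$. This changes neither the Galois cohomology at level $Q$ nor, by Lemma \ref{bounded}, the vanishing of $D_P$. Now $q=(q_i^{(k)})$ is an ultraprime with Frobenius $g$, and $Q^+=Q\cup\{q,q^c\}$ is a level satisfying (TW) and (A). Write $\varphi=\varphi_q$ and $\sigma=\sigma_q$. The numbers $w$ and $y$ continue to refer to $Q$.

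\begin{lem}\label{kolyvagin}
At level $Q^+$ we have $\Sel(V)=E\xi$, and \textup{(R)} holds.
\end{lem}

\begin{proof}
The representations $V$ and $V^\vee$ are acyclic at $q^c$. At $q$ the eigenvalue $1$ of $\varphi$ is simple, so the unramified and the singular parts of their $H^1$ are lines. By (c), $\xi'$ is non-zero at $q$, so by reciprocity no class in $\Sel(V)$ ramifies at $q$. By (b), $\Sel(V^\vee)$ is at most a line, and a non-zero class $\zeta$ in it has $\zeta(\sigma)\ne0$.

Take an ordinary deformation of $r$ over $B$. By Lemma \ref{ribet}, $B_{12}$ and $B_{21}$ have single generators $\beta$ and $\beta'$. Suppose that both are non-zero, and write the off-diagonal blocks as $\beta\,\mathbf b(\cdot)$ and $\beta'\mathbf b'(\cdot)$. Comparing the lower right entries of $\varphi\sigma=\sigma\varphi$ gives
$$\beta\beta'\big(\mathbf b'(\varphi)\mathbf b(\sigma)-\mathbf b'(\sigma)\mathbf b(\varphi)\big)=0 .$$
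As $\xi(\sigma)=0$, the bracket reduces to a non-zero multiple of $\langle\zeta(\sigma),\xi(\varphi)\rangle$. This is non-zero by (c), because $\zeta(\sigma)$ spans the invariants of $\varphi$ in $V^\vee$. Hence $\beta\beta'=0$ and the deformation splits.
\end{proof}

\begin{prop}\label{raise}
At level $Q^+$ we still have $D_P=0$.
\end{prop}

\begin{proof}
Write $D$ for this complex. There are $Nw+2N$ weight variables. By Theorem \ref{torsion} and Lemma \ref{duality}, $D$ has no cohomology below degree $j_0$ and is bounded by $j_0+Nd-1$. Lemma \ref{count} and \eqref{y} then give the following, for any list $\mathbf z$ of $2N$ elements of $\fm_A$:
\begin{equation}\label{rule}
\dim A/\Ann H^*(K(\mathbf z;D))\le y-a\quad\Longrightarrow\quad H^j(K(\mathbf z;D))=0\ \text{ for }j>j_0+1-a .
\end{equation}

Over $B$ we have $\Theta=\rho_B\oplus\chi_B$. Since Frobenius has distinct eigenvalues on $\rho$, the restrictions of $\rho_B$ at $q$ and $q^c$ are sums of characters. Let $\mathcal L\subset V_B$ be the line on which $\varphi$ acts by a lift $1+t$ of $1$, and let $\sigma$ act on it by $1+u$. The product of the discriminants in Lemma \ref{level} is $t^2$ times a unit. As $D_P=0$ at level $Q$,
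\begin{equation}\label{t}
\text{a power of $t$ kills }H^*(K(\mathbf s;D)).
\end{equation}

Modulo the radical of $(\mathbf s)$, the representations $\rho_B$ and $\chi_B$ have level $Q$. Dividing further by $nw-nd+1$ elements makes $\rho_B$ constant, by Lemma \ref{dim}. The resulting reduced ring is finite over the universal deformation ring of $\chi$ at level $Q$, which is regular of dimension $w-d+1$. By (d), $t$ and $\Phi_V$ are part of a regular system of parameters of the latter. Thus $\dim B/(\mathbf s,t)\le y-1$, and \eqref{rule} gives $H^j(K(\mathbf s;D))=0$ for $j>j_0$. Now $D$ is the direct limit of the complexes $K(\mathbf s^a;D)$, each of which is an iterated extension of copies of $K(\mathbf s;D)$. So $D$ is concentrated in degree $j_0$.

Let $M$ be the module of Theorem \ref{torsion}. If $M=0$ we are done. Otherwise $M$ is cyclic, by Lemma \ref{kolyvagin}. Let $B_1=A/\mathfrak b$ be the reduction of $B/\Ann M$. A power of $\mathfrak b$ kills $H^*(D)$, and there is a cocycle in $V_{B_1}$ that lifts the class $\xi$ and satisfies the conditions at $p$. Let $f$ and $h$ be the components in $\mathcal L$ of its values at $\varphi$ and $\sigma$. By (c), $f$ is a unit. Since $\xi$ is unramified at $q$, $h$ lies in the maximal ideal. The relation $\varphi\sigma=\sigma\varphi$ gives
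\begin{equation}\label{ufth}
uf=th\quad\text{in }B_1 .
\end{equation}

Let $1+u_2,\dots,1+u_{2N}$ be the eigenvalues of $\sigma$ on $\rho_B$ and of $\sigma_{q^c}$ on $\rho_B\oplus\chi_B$. Let $\mathbf z$ be a lift to $A$ of $(h,u_2,\dots,u_{2N})$. By \eqref{ufth}, $u$ vanishes in $B_1/(\mathbf z)$. So $\rho_B$ and $\chi_B$ are unramified at $q$ and $q^c$ over this ring, and the elements of $\mathbf s$ are nilpotent in it. For large $a$, $H^*(K(\mathbf z;D))$ is therefore a subquotient of $H^*(K(\mathbf z,\mathbf s^a;D))$. By \eqref{t} it is killed by a power of $t$, hence by a power of the ideal $(\mathfrak b,\mathbf z,t)$.

Over $B_1/(\mathbf z)$ the cocycle is also unramified at $q$ and $q^c$. Indeed $h=0$ there, and Frobenius minus $1$ is invertible on all the other lines. It is thus a Selmer class of level $Q$ lifting $\xi$. When we make $\rho_B$ constant as before, this forces $\Phi_V=0$. Hence $\dim B_1/(\mathbf z,t)\le y-2$, and \eqref{rule} gives $H^{j_0}(K(\mathbf z;D))=0$. This group is the part of the torsion module $H^{j_0}(D)$ killed by $\mathbf z$. So $D=0$.
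\end{proof}

\subsection{Proof of Theorem \ref{upper}}
We return to the original ultrafilter. By (d) there are Eisenstein points $x_k\to x$ of level $Q$ at which $g_k$ has the eigenvalue $\epsilon(g_k)^{\pm1}$ on $V$, where the sign will be chosen below. By Corollary \ref{lower} we have $D_{P'}=0$ at $x$, hence at $x_k$ for large $k$.

Now impose Iwahori level at $q^{(k)}$, with no weight variables there. By Proposition \ref{raise} and Lemma \ref{bounded} there is a $\nu$ such that $p^{\nu-1}$ kills the cohomology of the complex $K[p^\nu]$ belonging to $D_P$ at almost all $(k,i)$. That complex has Iwahori level at $q_i^{(k)}$ and its conjugate, and it is unchanged when $x$ is replaced by $x_k$ for almost all $k$. By Lemma \ref{bounded} again, we can fix a large $k$ such that $D_P=0$ at $x_k$ with Iwahori level at $q^{(k)}$.

Let $\mathcal H$ be the Iwahori--Hecke algebra of $\GL_N$ over $E$ with parameter $\lim_i\mathrm Nq_i^{(k)}$, which is not a root of unity. At this level, restriction gives a map of $\mathcal H$-modules
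\begin{equation}\label{inter}
H^*(D(\partial_P))\xleftarrow{\ \sim\ }H^*(D(\overline X))\longrightarrow H^*(D(\partial_{P'})).
\end{equation}
It is injective on spherical vectors, because $D_{P'}=0$ at level $Q$.

Let $\beta$ and $\alpha_1,\dots,\alpha_n$ be the Satake parameters of $\chi$ and $\rho$ at $q^{(k)}$. As $k$ is large they are distinct, and the only linked pair among them is the one we arranged, say $\{\beta,\alpha_1\}$. By Proposition \ref{strata} both ends of \eqref{inter} are parabolically induced from locally finite modules. All exponents of the inducing module have $\beta$ in the first position on the left, and in the last position on the right. The left side is non-zero by Lemma \ref{boundary}, so it contains the principal series $\beta\times\alpha_1\times\dots\times\alpha_n$.

Choose the sign so that the principal series $\beta\times\alpha_1$ of $\GL_2$ has a one-dimensional submodule. Inducing that submodule gives a submodule $\Sigma$ of the left side which contains a spherical vector. In every exponent of $\Sigma$, $\beta$ precedes $\alpha_1$, so $\beta$ is never last. By Frobenius reciprocity $\Sigma$ has no non-zero map to the right side of \eqref{inter}. This contradicts injectivity on spherical vectors and proves Theorem \ref{upper}.\qed

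\section{Bloch--Kato conjecture for $\GL_n$}\label{s6}

\subsection{The constant term}
Write $L(V_0,s)=L(\pi^u,s-\mathsf w/2)$ with $\pi^u$ unitary. The integer $\mathsf w$ is the weight of $V_0$, and $s=0$ is central when $\mathsf w=-1$.

\begin{prop}\label{constant}
Let $\mathsf w\ge-1$. Then $D_P\ne0$ at $x_0$ if and only if $\mathsf w=-1$ and $L(V_0,0)=0$.
\end{prop}

\begin{proof}
The Hodge--Tate weights of $r$ at $x_0$ are distinct, so they determine an algebraic coefficient system $\mathcal V$ for $\GL_N$. By Hida's control theorem \cite[\S5.2]{ACC}, $D_P=0$ if and only if
$$\mathrm{res}:H^*(X,\mathcal V)\to H^*(\partial_P,\mathcal V)$$
is bijective on the generalized eigenspaces of $x_0$. The eigenspace on the right is non-zero by Lemma \ref{boundary}.

Pass to the limit over all levels and to the part with the unramified eigenvalues of $r$. Let $I_P$ and $I_{P'}$ be the representations induced from the corresponding cuspidal data, tensored with the symmetric algebra that accounts for derivatives in the inducing parameter. This parameter is $\mathsf w/2$ for $P$ and $-\mathsf w/2$ for $P'$. By \cite{Fr,FS}, the source of $\mathrm{res}$ is the relative Lie algebra cohomology of the space $\mathcal E$ of automorphic forms with this cuspidal support. The target is that of $I_P$, and $\mathrm{res}$ is induced by the constant term. Since $n\ge2$, $P$ and $P'$ are not conjugate, so the Eisenstein series have no poles in the closed right half-plane \cite{MW}. Their Taylor coefficients identify $\mathcal E$ with $I_P$ if $\mathsf w\ge0$, and with $I_{P'}$ if $\mathsf w=-1$.

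If $\mathsf w\ge0$, the constant term along $P$ is the identity of $I_P$, so $\mathrm{res}$ is bijective. If $\mathsf w=-1$, it is the germ at $s=1/2$ of the intertwining operator
$$\frac{\Lambda(\pi^u,s)}{\varepsilon(\pi^u,s)\,\Lambda(\pi^u,s+1)}\ \mathcal N(s):I_{P'}\to I_P ,$$
where $\Lambda$ is the completed $L$-function. The local components of $\pi^u$ are unitary and generic, so the normalized operator $\mathcal N(s)$ is holomorphic and invertible at $1/2$ \cite[I.10]{MW}. The scalar factor is holomorphic there, and vanishes exactly when $L(V_0,0)=0$. If it does not vanish, $\mathrm{res}$ is bijective. If it vanishes, $\mathrm{res}$ is an isomorphism composed with a locally nilpotent Hecke-equivariant operator, so it is not bijective on the eigenspace of $x_0$.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{main}
Let $F$ be a CM field containing an imaginary quadratic field, and $p$ an odd prime that splits completely in $F$. Let $\pi$ be a regular algebraic cuspidal representation of $\GL_n(\mathbf A_F)$, $n\ge2$, satisfying \textup{(H1)--(H3)}. Let $s_0$ be a critical integer and $V=r_\pi(s_0)$.
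\begin{enumerate}[(i)]
\item If $L(r_\pi,s_0)\ne0$, then $H^1_f(F,V)=H^1_f(F,V^\vee(1))=0$. In particular this holds whenever $s_0$ is not central.
\item If $L(r_\pi,s_0)=0$ and $H^2(F_v,V)=0$ for all $v\nmid p$, then $H^1_f(F,V)\neq0$.
\end{enumerate}
\end{thm}

\begin{proof}
Non-central critical values are non-zero, by the theorem of Jacquet and Shalika and the functional equation. Since $V$ is critical, Poitou--Tate duality gives $\dim H^1_f(F,V)=\dim H^1_f(F,V^\vee(1))$. Replacing $V$ by $V^\vee(1)$ if necessary, we may assume that its weight $\mathsf w$ is at least $-1$. The critical integers form an interval symmetric about the centre, so by (H3) $V(1)$ is critical too. We take $V_0=V$.

At $v\mid p$ the exponents of the unitary principal series $\pi^u_v$ lie strictly between $-1/2$ and $1/2$. So the characters of $V|_{G_v}$ have Frobenius weight greater than $\mathsf w-1\ge-2$, and none of them is $\epsilon$. None is trivial, as no Hodge--Tate weight is zero. Thus $V$ is non-exceptional. Since $V_v^+$ is the part of negative Hodge--Tate weight, a count of dimensions shows that $H^1_f(F_v,V)$ is the image of $H^1(F_v,V_v^+)$. Hence $H^1_f(F,V)=\Sel(V_0)$.

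Part (i) now follows from Proposition \ref{constant} and Theorem \ref{upper}. The hypothesis on $H^2$ in (ii) is condition (L), by the local Euler characteristic formula. So (ii) follows from Proposition \ref{constant} and Corollary \ref{lower}.
\end{proof}

By the same bound on exponents, the local hypothesis in (ii) holds wherever $\pi_v$ is a principal series, and wherever the monodromy of $r_\pi$ is the one predicted by $\pi_v$.

\begin{cor}\label{bianchi}
Let $f$ be a cuspidal newform of weight $k\ge3$ over an imaginary quadratic field $F$. Assume that $f$ is not its own twist by a non-trivial character, and that $f^c$ is not a twist of $f$. Let $p$ be an odd prime, split in $F$ and prime to the level, such that $f$ is ordinary at both places above $p$. Let $\theta$ be a Hecke character of finite order and $1\le s_0\le k-1$. If $s_0\ne k/2$, or if $L(f,\theta,k/2)\neq0$, then
$$H^1_f(F,r_f\otimes\theta(s_0))=0 .$$
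\end{cor}

\begin{proof}
The critical integers are $1,\dots,k-1$, so only (H2) needs checking. If $r_f$ were reducible, its constituents would be de Rham, hence algebraic Hecke characters, contradicting cuspidality. It is not induced, as $f$ has no self-twist, and its projective image is infinite, as its Hodge--Tate weights are distinct. So the Zariski closure of its image contains $\SL_2$. By Goursat's lemma, (H2) can fail only if $r_f^c$ is a twist of $r_f$, which we have excluded.
\end{proof}

\subsection{Comparison with other results}\label{compare}
For elliptic modular forms the implication in Theorem \ref{main}(i) is due to Kato \cite{Ka}. Over CM fields it is proved for certain conjugate self-dual Rankin--Selberg motives in \cite{LTXZZ}. Both proofs start from special classes on Shimura varieties, and (H2) excludes the conjugate self-dual case.

Over an imaginary quadratic field one can reach some Bianchi forms through a non-cohomological lift to $\mathrm{GSp}_4$. Loeffler and Zerbes \cite{LZ1} use this to treat elliptic curves of analytic rank zero, assuming that an eigenvariety is smooth. Their case of weight $2$ is the one our method misses. For representations that are not conjugate self-dual, the vanishing of the adjoint Selmer group is proved in \cite{AHTW2}. We know of no earlier proof of Theorem \ref{main}(i) for the standard $L$-functions of such representations, even for $n=2$.

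\end{document}
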